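\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\title[Singular sets of perimeter minimizers]{Singular sets of perimeter minimizers in Carnot groups: step-independent and logarithmic bounds}
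\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the Hausdorff dimension of the singular set of a perimeter minimizer in a Carnot group of homogeneous dimension $Q$ and arbitrary step $s$. The boundary points at which no blow-up is a vertical half-space have dimension at most $Q-2$, whatever the step. With $H_s=1+\frac12+\dots+\frac1s$, the boundary points outside the reduced boundary have dimension at most $Q-1-1/H_s$, and the blow-up is a unique vertical half-space outside a set of dimension at most $Q-1-1/(2H_s+1)$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a perimeter minimizing set is how many of its boundary points fail to look flat at small scales. In Euclidean space the answer comes from the monotonicity formula and Federer's dimension reduction \cite{F2}. For elliptic integrands it comes from the curvature estimates of Schoen, Simon and Almgren \cite{SSA}. In this paper we study the question in Carnot groups, where neither tool is available.

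A Carnot group $\G$ is a stratified nilpotent Lie group. Its horizontal vector fields define a distance, for which $\G$ has Hausdorff dimension $Q$, and a perimeter, which is a $(Q-1)$-dimensional quantity. The flat sets are the vertical half-spaces, that is, the preimages of the half-spaces of the abelianization of $\G$.

Blow-ups of sets of finite perimeter were first studied by Franchi, Serapioni and Serra Cassano \cite{FSSC2}. At a point of the reduced boundary $\partial^*E$, every blow-up has constant horizontal normal. In step $2$ such a set is a vertical half-space, but in higher step it need not be \cite{FSSC2,BL}. Ambrosio, Kleiner and Le Donne \cite{AKL} proved that, in every Carnot group, \emph{some} blow-up is a vertical half-space at almost every point; see also \cite{DLMV}. The recent preprint \cite{DG} proves that the blow-up is unique at almost every point. All these statements allow an arbitrary exceptional set of zero perimeter.

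For minimizers one expects a much smaller exceptional set. Leonardi and Rigot \cite{LR} proved that isoperimetric sets have Ahlfors regular boundary. In the Heisenberg groups $\HH^n$ there are a Lipschitz approximation \cite{M} and, for $n\ge2$, a height estimate \cite{MV}. On the other hand, minimizers in $\HH^1$ can be singular along horizontal lines, which have dimension $Q-3$; see \cite{CHY,R}. As far as we know, the literature contains no bound below $Q-1$ for the dimension of the singular set of a general minimizer in a Carnot group of arbitrary step.

We prove three such bounds. They hold in every Carnot group, for every $\Lambda$-minimizer $E$ of the perimeter, and in particular for isoperimetric sets. No regularity of $E$ is assumed. Let $\Sigma(E)$ be the set of boundary points at which no blow-up is a vertical half-space. Then
\[
\dim \Sigma(E)\le Q-2
\]
(see Theorem \ref{thmB}). So for minimizers the exceptional set in the theorem of \cite{AKL} loses a whole dimension, independently of the step. For properties involving all small scales, our gain decreases only logarithmically with the step $s$. Put $H_s:=1+\frac12+\dots+\frac1s\le 1+\log s$. Let $\Sing(E)$ be the set of boundary points at which the rescalings of $E$ do not converge to a vertical half-space. Then
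\[
\dim(\partial E\setminus\partial^*E)\le Q-1-\frac1{H_s},\qquad
\dim \Sing(E)\le Q-1-\frac1{2H_s+1}
\]
(see Theorems \ref{thmA} and \ref{thmC}). The proofs do not use \cite{DG}. We do not determine the optimal exponents, since the best lower bound that we know is $Q-3$, and we make no claim about smoothness near the remaining points.

The main idea is to regularize a calibration of $E$ and to leave $E$ itself untouched. A right translation moves all points by the same distance, so it changes the flux of a bounded field through $\partial E$ very little, provided that the translated field is still divergence free. This is true for central translations. For Theorem \ref{thmB} we use this fact one layer at a time, with a blow-up after each layer. For Theorem \ref{thmA} we treat all layers at once, with a kernel that has a different scale in each layer. The harmonic number comes from the ratios of these scales. For Theorem \ref{thmC} we add a dimension reduction for dilations that fix the normal direction.

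Several ingredients are classical. The existence of calibrations by duality goes back to Federer \cite{F3}, and the pairing of a bounded field with a $BV$ function to Anzellotti \cite{An}. Calibrations in Carnot groups appear in \cite{BSV}. Anisotropic kernels were used to reduce commutators by Bouchut \cite{Bo} and Ambrosio \cite{A}. The use of the adjoint representation in Section \ref{secCN} is due to \cite{AKL}. The good points of Section \ref{secU} are selected by a maximal function, as in the Lipschitz approximation of minimal boundaries \cite{M}.

The paper is organized as follows.\\
\textbf{Section 2} fixes the notation and lists the known results that we use.\\
\textbf{Section 3} constructs calibrations and derives density estimates.\\
\textbf{Section 4} estimates the complement of the reduced boundary.\\
\textbf{Section 5} contains a dimension reduction for sets with constant normal.\\
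\textbf{Section 6} proves the bound $Q-2$ for $\Sigma(E)$.\\
\textbf{Section 7} proves the bound for $\Sing(E)$.\\
\textbf{Section 8} gives examples of dimension $Q-3$ in every step.

\section{Notations and preliminary results}

\subsection{Carnot groups}
Let $\G$ be a connected and simply connected Lie group with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$, where $[V_1,V_k]=V_{k+1}$, $V_s\ne\{0\}$ and $V_{s+1}=\{0\}$. We assume $s\ge2$. We identify $\mathfrak g$ with the left invariant vector fields. We fix a scalar product on each layer and an orthonormal basis $X_1,\dots,X_m$ of $V_1$, and we write
\[
\nabla u=\sum_i (X_iu)X_i,\qquad \dive\sigma=\sum_iX_i\sigma_i\quad\text{for }\sigma=\sum_i\sigma_iX_i .
\]
The dilation $\delta_\lambda$ is the automorphism that multiplies $V_k$ by $\lambda^k$. The Haar measure, denoted by $|\cdot|$ or $dx$, is bi-invariant and scales by $\lambda^Q$, where $Q=\sum_kk\dim V_k$.

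We denote by $d$ the Carnot--Carath\'eodory distance and by $B(x,r)$ its open balls, and we put $\|g\|=d(0,g)$. The $V_1$-component of $\log x$ is denoted by $x^1$. The map $x\mapsto x^1$ is a $1$-Lipschitz homomorphism. For a unit vector $v\in V_1$, the \emph{vertical half-space} with normal $v$ is $S^+(v):=\{x:\langle x^1,v\rangle>0\}$. A number is \emph{dyadic} if it is an integer power of $2$.

\subsection{Caccioppoli sets and perimeter minimizers}
A function $u$ is locally $BV$ if it is locally integrable and its distributional horizontal gradient $Du$ is a $V_1$-valued Radon measure. A set $E$ has locally finite perimeter if $\chi_E$ is locally $BV$. In this case we write
\[
D\chi_E=\nu_E\,\mu_E,\qquad \mu_E=|D\chi_E|,\qquad \partial E:=\spt\mu_E .
\]
The \emph{reduced boundary} $\partial^*E$ consists of the points $x\in\partial E$ at which the $\mu_E$-averages of $\nu_E$ on $B(x,r)$ converge to a unit vector as $r\to0$. We denote this vector by $\nu_E(x)$. A \emph{blow-up} of $E$ at $x$ is an $L^1_{loc}$ limit of the sets $E_{x,r}:=\delta_{1/r}(x^{-1}E)$ along a sequence $r\to0$.

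We use the standard properties of $BV$ functions from \cite{FSSC1,GN}: lower semicontinuity, compactness in $L^1_{loc}$, the coarea formula, and the isoperimetric inequalities
\begin{equation}\label{iso}
|F|^{\frac{Q-1}Q}\le C\mu_F(\G),\qquad
\min\{|E\cap B|,|B\setminus E|\}^{\frac{Q-1}Q}\le C\mu_E(B),
\end{equation}
where $F$ is bounded and $B$ is a ball.

Mollification on the left, $u_k(x)=\int\rho_k(y)u(y^{-1}x)\,dy$, commutes with $\nabla$; see \cite{FS}. Hence $u_k\to u$ in $L^1_{loc}$ and $|\nabla u_k|\,dx\to|Du|$ weakly as measures. Integrating along a horizontal curve from $0$ to $g$ and using the right invariance of $dx$, we obtain
\begin{equation}\label{transl}
\int_\G|u(xg)-u(x)|\,dx\le\|g\|\,|Du|(\G)\qquad\text{for } u\in BV(\G).
\end{equation}

\begin{defi}
Let $\Omega\subset\G$ be open and $\Lambda\ge0$. A set $E$ of locally finite perimeter in $\Omega$ is a \emph{$\Lambda$-minimizer} in $\Omega$ if
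\[
\mu_E(V)\le\mu_F(V)+\Lambda|E\triangle F|\qquad\text{whenever } V\text{ is open and } E\triangle F\Subset V\Subset\Omega .
\]
The sets $\partial E$, $\Sigma(E)$ and $\Sing(E)$ are then understood as subsets of $\Omega$.
\end{defi}

\begin{rem}
Suppose that $E$ minimizes the perimeter among sets of the same volume. By scaling, $\mu_F(\G)\ge\mu_E(\G)(|F|/|E|)^{(Q-1)/Q}$ for all $F$ of finite volume. Hence $E$ is a $\Lambda$-minimizer with $\Lambda=\mu_E(\G)/|E|$.
\end{rem}

\subsection{Hausdorff measures}
Let $\M$ be a graded group with dilations $D_\lambda$ and a left invariant homogeneous distance. We write $\Ha^a$ and $\dim$ for Hausdorff measure and dimension. We need three facts.

\begin{enumerate}
\item[(H1)] Suppose that, for every small dyadic $r$, the set $N_r$ is covered by $Cr^{-a}$ balls of radius $Cr$. Then the set of points that lie in infinitely many $N_r$ has dimension at most $a$.
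\item[(H2)] If $\lambda$ is a Radon measure and $a>b\ge0$, then $\lambda(B(x,r))=o(r^b)$ as $r\to0$ for $\Ha^a$-a.e.\ $x$.
\item[(H3)] Let $S$ be closed and $a>0$. For $\Ha^a$-a.e.\ $x\in S$ there are $r_j\to0$ such that the sets $D_{1/r_j}(x^{-1}S)\cap\overline B(0,1)$ converge, in the Hausdorff distance, to a set of positive $\Ha^a$-measure.
\end{enumerate}

Fact (H1) follows from the definition of $\Ha^a$, and (H2) follows from (H1) and the $5r$-covering lemma. Fact (H3) is the argument of \cite{F2}. The Hausdorff content $\Ha^a_\infty$ of $S$ has positive upper density at $\Ha^a$-a.e.\ point of $S$ by \cite[2.10.19]{F1}, and $\Ha^a_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets.

\section{Calibrations}

Let $E$ have locally finite perimeter in an open set $U$. Let $\tau:U\to V_1$ be measurable, with $|\tau|\le1$ and $\dive\tau\in L^\infty$. The \emph{defect} of $\tau$ with respect to $E$ is the distribution
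\begin{equation}\label{defect}
\lambda_{E,\tau}(\eta):=\int\eta\,d\mu_E+\int_E\big(\langle\tau,\nabla\eta\rangle+\eta\dive\tau\big)\,dx,\qquad\eta\in C_c^\infty(U).
\end{equation}
If $u_k$ are the mollifications of $\chi_E$, then $\lambda_{E,\tau}(\eta)=\lim_k\int\eta\,(|\nabla u_k|-\langle\tau,\nabla u_k\rangle)\,dx$. So the defect is a nonnegative Radon measure. For smooth $\tau$ it equals $(1-\langle\tau,\nu_E\rangle)\mu_E$. By mollification, \eqref{defect} also holds for Lipschitz $\eta$ with compact support.

\begin{defi}
The pair $(E,\sigma)$ is \emph{$\Lambda$-calibrated} in $U$ if $|\sigma|\le1$, $|\dive\sigma|\le\Lambda$ and $\lambda_{E,\sigma}=0$ in $U$.
\end{defi}

\begin{prop}\label{calib}
If $E$ is a $\Lambda$-minimizer in $\Omega$ and $U\Subset\Omega$ is open, then there is $\sigma$ such that $(E,\sigma)$ is $\Lambda$-calibrated in $U$.
\end{prop}

\begin{proof}
Choose an open set $V$ with $U\Subset V\Subset\Omega$, and $\zeta\in C_c^\infty(V)$ with $0\le\zeta\le1$ and $\zeta=1$ on $U$. By truncation and the coarea formula,
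\[
\mu_E(V)\le|Du|(V)+\Lambda\|u-\chi_E\|_{L^1}
\]
for every $BV$ function $u$ such that $u-\chi_E$ has compact support in $V$. We take $u=\zeta(u_k+\psi)+(1-\zeta)\chi_E$, where $u_k$ are the mollifications of $\chi_E$ and $\psi\in C_c^\infty(U)$. This gives
\[
\int\zeta\,d\mu_E\le\int\zeta|\nabla u_k+\nabla\psi|+\Lambda\int|\psi|+\int(|\nabla\zeta|+\Lambda\zeta)|u_k-\chi_E| .
\]
Since $\int\zeta|\nabla u_k|\to\int\zeta\,d\mu_E$, there are $\eps_k\to0$, independent of $\psi$, such that
\[
\int_U|\nabla u_k|-\eps_k\le\int_U|\nabla u_k+\nabla\psi|+\Lambda\int_U|\psi| .
\]

Consider $L^1(U,V_1)\times L^1(U)$ with the seminorm $\|v\|_{L^1}+\Lambda\|w\|_{L^1}$. The last inequality bounds from below the distance of $(\nabla u_k,0)$ from the subspace of pairs $(\nabla\psi,\psi)$. By the Hahn--Banach theorem there are $\sigma_k$ and $\vartheta_k$ with
\[
|\sigma_k|\le1,\qquad|\vartheta_k|\le\Lambda,\qquad\dive\sigma_k=\vartheta_k,\qquad
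\int_U\big(|\nabla u_k|-\langle\sigma_k,\nabla u_k\rangle\big)\le\eps_k .
\]
Therefore, for $\eta\in C_c^\infty(U)$,
\[
\int\eta|\nabla u_k|+\int u_k\big(\langle\sigma_k,\nabla\eta\rangle+\eta\vartheta_k\big)\longrightarrow0 .
\]
Any weak$^*$ limit point $\sigma$ of $(\sigma_k)$ has the required properties.
\end{proof}

Our theorems are local, so it is enough to prove them for calibrated pairs. The following density estimates will be used in two situations.

\begin{lem}\label{dens}
There are $c_0,c,C>0$, depending only on $\G$, with the following property. Let $E$ have finite perimeter in $B(x,R)$ and let $x\in\partial E$. Assume one of these conditions:
\begin{enumerate}
\item $(E,\sigma)$ is $\Lambda$-calibrated in $B(x,R)$ and $\Lambda R\le c_0$;
\item for some unit vector $X\in V_1$, we have $X\chi_E(B(x,r))\ge\frac12\mu_E(B(x,r))$ for all $r<R$.
\end{enumerate}
Then, for $r\le R$,
\[
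\min\{|E\cap B(x,r)|,|B(x,r)\setminus E|\}\ge cr^Q,\qquad\mu_E(B(x,r))\ge cr^{Q-1},
\]
and $\mu_E(B(x,r))\le Cr^{Q-1}$ for $r\le R/2$.
\end{lem}

\begin{proof}
Let $m(r)=|E\cap B(x,r)|$. This function is positive and locally Lipschitz. Put $\Lambda=0$ in case (2). We use the test functions $\eta_h=\min\{1,(r-d(x,\cdot))_+/h\}$ and let $h\to0$. In both cases we get $\mu_E(B(x,r))\le2m'(r)+\Lambda m(r)$ for a.e.\ $r$. Integrating this over $(r,2r)$ gives the upper bound.

Lower semicontinuity, applied to $\eta_h\chi_E$, shows that $E\cap B(x,r)$ has perimeter at most $\mu_E(B(x,r))+m'(r)$. By \eqref{iso}, $m^{1-1/Q}\le C(m'+\Lambda m)$. If $c_0$ is small, the last term can be absorbed, and so $m(r)\ge cr^Q$. The same argument applies to the complement of $E$. The second inequality in \eqref{iso} completes the proof.
\end{proof}

\begin{lem}\label{limit}
Let $R_j\to\infty$. Let $E_j$ have finite perimeter in $B(0,R_j)$, and let $\tau_j$ be fields on $B(0,R_j)$ with $|\tau_j|\le1$. Suppose that $\|\dive\tau_j\|_\infty\to0$ and that $\lambda_{E_j,\tau_j}(B)\to0$ for every ball $B$. Then, along a subsequence, $E_j\to E$ in $L^1_{loc}$ and $\tau_j\to\tau$ weakly$^*$, where $(E,\tau)$ is $0$-calibrated in $\G$.
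\end{lem}

\begin{proof}
By \eqref{defect} the measures $\mu_{E_j}$ are locally uniformly bounded, so the limits exist, and $\dive\tau=0$. The volume integral in \eqref{defect} passes to the limit. For $\eta\ge0$, lower semicontinuity then gives $\lambda_{E,\tau}(\eta)\le\liminf_j\lambda_{E_j,\tau_j}(\eta)=0$.
\end{proof}

In particular, if $(E,\sigma)$ is $\Lambda$-calibrated near $x$, then every sequence $E_{x,r_j}$ with $r_j\to0$ has a subsequence converging to a set that is $0$-calibrated in $\G$.

\begin{rem}\label{bdry}
Suppose that $E_j\to E$ in $L^1_{loc}$ and $x_j\to x$, and that Lemma \ref{dens} applies to $E_j$ at $x_j$ with a fixed radius $R$. The volume bounds pass to the limit, so $x\in\partial E$.
\end{rem}

\section{The reduced boundary}

In this section we prove the following theorem.

\begin{theorem}\label{thmA}
Let $E$ be a $\Lambda$-minimizer in an open subset of a Carnot group of step $s$. Then
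\[
\dim(\partial E\setminus\partial^*E)\le Q-1-\frac1{H_s}.
\]
More precisely, let $\alpha\in(0,1)$. Outside a set of dimension at most $Q-1-\frac{1-\alpha}{H_s}+2\alpha$, every $x\in\partial E$ belongs to $\partial^*E$ and satisfies
\begin{equation}\label{decay}
r^{1-Q}\int_{B(x,r)}|\nu_E-\nu_E(x)|^2\,d\mu_E=O(r^{2\alpha})\qquad\text{as }r\to0 .
\end{equation}
\end{theorem}

The proof rests on an approximation of the normal by smooth fields.

\begin{prop}\label{approx}
Let $(E,\sigma)$ be $\Lambda$-calibrated in $U$ and let $U'\Subset U$ be open. There is $C>0$ such that, for every small $t>0$, there is a smooth field $\sigma_t:U'\to V_1$ with
\[
\int_{U'}|\nu_E-\sigma_t|^2\,d\mu_E\le Ct,\qquad|\nabla\sigma_t|\le Ct^{-H_s}.
\]
\end{prop}

\begin{proof}
Fix $\eta\in C_c^\infty(U)$ with $\eta\ge0$ and $\eta=1$ on $U'$. Put $\vartheta=\dive\sigma$, and extend $\sigma$ and $\vartheta$ by zero outside $U$. The constants below do not depend on $t$.

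\textbf{Step 1.} We choose the kernel. We use the coordinates
\[
g=\exp(g_1)\exp(g_2)\cdots\exp(g_s),\qquad g_k\in V_k ,
\]
in which the Haar measure is the Lebesgue measure. Let $X_i^R$ be the right invariant field that equals $X_i$ at the identity. Both fields have the same constant $V_1$-component. For $k\ge2$, their $V_k$-components are polynomials that are $\delta_\lambda$-homogeneous of degree $k-1$. Hence both fields preserve the Lebesgue measure, and
\begin{equation}\label{diff}
X_i^R-X_i=\sum_{k=2}^s\big(L_{ik}\,g_{k-1}+P_{ik}(g_1,\dots,g_{k-2})\big)\cdot\partial_{g_k}.
\end{equation}
Here $L_{ik}:V_{k-1}\to V_k$ is linear, $P_{ik}$ is homogeneous of degree $k-1$, and $P_{i2}=0$.

Define scales $r_1<\dots<r_s$ by
\begin{equation}\label{scales}
r_s=t,\qquad r_{k-1}=t^{1/k}\,r_k\quad(2\le k\le s),\qquad\text{so that}\quad r_1=t^{H_s}.
\end{equation}
Let $\rho_k$ be a smooth even probability density supported in the unit ball of $V_k$, and put
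\[
\rho(g):=\prod_{k=1}^sr_k^{-k\dim V_k}\rho_k(g_k/r_k^k).
\]
On $\spt\rho$ we have $\|\exp g_k\|\le Cr_k$, and so $\|g\|\le Ct$. Moreover $\|\partial_{g_k}\rho\|_{L^1}\le Cr_k^{-k}$. We define
\[
\sigma_t(x):=\int\sigma(xg)\rho(g)\,dg,\qquad\vartheta_t(x):=\int\vartheta(xg)\rho(g)\,dg .
\]
Then $|\sigma_t|\le1$ and $X_i\sigma_t(x)=-\int\sigma(xg)X_i^R\rho(g)\,dg$. Consequently
\[
|\nabla\sigma_t|\le C\Big(r_1^{-1}+\sum_{k=2}^sr_{k-1}^{k-1}r_k^{-k}\Big)\le Cr_1^{-1}=Ct^{-H_s}.
\]
For $x$ near $\spt\eta$ and small $t$, left invariance gives $-\sum_i\int\sigma_i(xg)X_i\rho(g)\,dg=\vartheta_t(x)$. Hence
\begin{equation}\label{comm}
\dive\sigma_t(x)=\vartheta_t(x)-\sum_i\int\sigma_i(xg)\,(X_i^R-X_i)\rho(g)\,dg .
\end{equation}

\textbf{Step 2.} We compute the defect of $\sigma_t$. Since $\lambda_{E,\sigma}=0$, formulas \eqref{defect} and \eqref{comm} give
\begin{equation}\label{three}
\lambda_{E,\sigma_t}(\eta)=\int_E\langle\sigma_t-\sigma,\nabla\eta\rangle+\int_E\eta(\vartheta_t-\vartheta)-\sum_i\int\Theta_i\,(X_i^R-X_i)\rho\,dg ,
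\end{equation}
where
\[
\Theta_i(g):=\int(\eta\chi_E)(x)\,\sigma_i(xg)\,dx=\int(\eta\chi_E)(yg^{-1})\,\sigma_i(y)\,dy .
\]
The functions $\chi_E\nabla\eta$ and $\eta\chi_E$ are in $BV(\G)$. In the first two integrals of \eqref{three} we move the right translation onto these functions. By \eqref{transl}, both integrals are $O(t)$.

\textbf{Step 3.} We estimate the last term of \eqref{three}. Let $g\in\spt\rho$, and let $g^{(k)}$ be obtained from $g$ by replacing $g_k$ with $0$. Then
\[
g^{(k)}g^{-1}=a\exp(-g_k)a^{-1},\qquad a=\exp(g_1)\cdots\exp(g_{k-1}).
\]
The scales increase with the layer, so $\|g^{(k)}g^{-1}\|\le Cr_k$. By \eqref{transl}, $|\Theta_i(g)-\Theta_i(g^{(k)})|\le Cr_k$. Suppose now that $\kappa$ is supported in $\spt\rho$ and has zero integral in $g_k$ for all values of the other variables. Since $\Theta_i(g^{(k)})$ does not depend on $g_k$, we get
\begin{equation}\label{cancel}
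\Big|\int\Theta_i\,\kappa\,dg\Big|\le Cr_k\|\kappa\|_{L^1}.
\end{equation}

We apply this to each term of \eqref{diff}. The function $(L_{ik}g_{k-1})\cdot\partial_{g_k}\rho$ is odd in $g_{k-1}$. By \eqref{cancel} with index $k-1$, its contribution is at most
\[
Cr_{k-1}\cdot r_{k-1}^{k-1}r_k^{-k}=C(r_{k-1}/r_k)^k=Ct .
\]
For $k\ge3$, the function $P_{ik}\cdot\partial_{g_k}\rho$ has zero integral in $g_k$. Its contribution is at most
\[
Cr_k\cdot r_{k-2}^{k-1}r_k^{-k}\le C(r_{k-2}/r_{k-1})^{k-1}=Ct .
\]
We have proved that $\int\eta(1-\langle\sigma_t,\nu_E\rangle)\,d\mu_E\le Ct$. Since $|\nu_E-\sigma_t|^2\le2(1-\langle\sigma_t,\nu_E\rangle)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $U'$ be as in Proposition \ref{approx} and let $S\subset\partial E\cap U'$ be compact. For small dyadic $r$ put $t=t(r)=r^{(1-\alpha)/H_s}$ and
\[
N_r:=\Big\{x\in S:\int_{B(x,r)}|\nu_E-\sigma_t|^2\,d\mu_E>r^{Q-1+2\alpha}\Big\}.
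\]
By the $5r$-covering lemma, $N_r$ is covered by $Ct\,r^{1-Q-2\alpha}$ balls of radius $5r$. By (H1), the points lying in infinitely many $N_r$ form a set of dimension at most $Q-1-\frac{1-\alpha}{H_s}+2\alpha$.

Let $x$ be any other point of $S$, and put $v_r=\sigma_{t(r)}(x)$. The oscillation of $\sigma_{t(r)}$ on $B(x,r)$ is at most $Cr^\alpha$. Hence
\[
\int_{B(x,r)}|\nu_E-v_r|^2\,d\mu_E\le Cr^{Q-1+2\alpha}
\]
for all small dyadic $r$. Lemma \ref{dens} gives $|v_r-v_{r/2}|\le Cr^\alpha$. So $v_r$ converges to a vector $v$, with $|v_r-v|\le Cr^\alpha$. Thus \eqref{decay} holds with $v$ in place of $\nu_E(x)$. It follows that $|v|=1$, $x\in\partial^*E$ and $v=\nu_E(x)$. The first assertion follows by letting $\alpha\to0$.
\end{proof}

\section{Sets with constant normal}\label{secCN}

Fix a unit vector $X\in V_1$, and let $X^\perp$ be its orthogonal complement in $V_1$. A set $E\subset\G$ has \emph{constant normal $X$} if $X\chi_E\ge0$ and $Y\chi_E=0$ for all $Y\in X^\perp$. Equivalently, $(E,X)$ is $0$-calibrated in $\G$. By Lemma \ref{limit}, these sets form a compact class in $L^1_{loc}$.

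Put $\mathfrak w=X^\perp\oplus V_2\oplus\dots\oplus V_s$ and $\W=\exp\mathfrak w$. Every $x\in\G$ can be written uniquely as
\[
x=w(x)\exp(h(x)X),\qquad w(x)\in\W,\quad h(x)=\langle x^1,X\rangle .
\]

When $\G$ is a \emph{free} Carnot group there is a second family of dilations. For $\lambda>0$, let $A_\lambda$ be the automorphism that fixes $X$ and multiplies $X^\perp$ by $\lambda$. It acts diagonally on $\mathfrak w$ with positive integer weights. We denote the sum of these weights by $q$, so that $q\ge2$ and $A_\lambda$ has Jacobian $\lambda^q$. By \cite{HS} there is a left invariant distance $d_\W$ on $\W$ that is homogeneous for $A_\lambda$. We denote its balls by $B_\W$. Rotations of $V_1$ extend to isometric automorphisms of a free group, so all constants attached to these objects can be taken independent of $X$.

The next proposition covers two cases:
\begin{enumerate}
\item[(a)] $\M=\G$, with the distance $d$, $D_\lambda=\delta_\lambda$ and $n=Q$;
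\item[(b)] $\G$ is free and $\M=\W$, with the distance $d_\W$, $D_\lambda=A_\lambda$ and $n=q$.
\end{enumerate}

\begin{prop}\label{reduction}
Suppose that a closed set $S(E)\subset\M$ is assigned to every set $E$ with constant normal $X$, and that the following conditions hold.
\begin{enumerate}
\item $S(E)=\emptyset$ if $E=\{h>c\}$ for some $c\in[-\infty,+\infty]$.
\item Let $x\in\M$ and $r_j\to0$. If $D_{1/r_j}(x^{-1}E)\to E'$ in $L^1_{loc}$, and if $y_j\in D_{1/r_j}(x^{-1}S(E))$ converge to $y$, then $y\in S(E')$.
\end{enumerate}
Then $\dim S(E)\le n-2$ for every $E$.
\end{prop}

\begin{proof}
Suppose that $\Ha^a(S(E))>0$ for some $E$ and some $a>n-2$. Consider the pairs $(E,\mathfrak h)$ such that $\Ha^a(S(E))>0$, $\mathfrak h$ is a $D_\lambda$-invariant subalgebra with $X^\perp\subset\mathfrak h\subset\mathfrak w$, and $Y\chi_E=0$ for all $Y\in\mathfrak h$. Such pairs exist, because the fields that annihilate $\chi_E$ form a subalgebra. Choose a pair for which $\mathfrak h$ has maximal dimension.

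Suppose that $[\mathfrak h,X]\subset\mathfrak h$. Then $\mathfrak h\oplus\R X$ is a subalgebra containing $V_1$, so $\mathfrak h=\mathfrak w$. In this case $\chi_E$ is a nondecreasing function of $h$, which contradicts (1). Hence there is an eigenvector $Y\in\mathfrak h$ of the dilations such that $Z_1:=[Y,X]\notin\mathfrak h$.

The function $\chi_E$ is invariant under right translation by $\exp(tY)$. Therefore $(\Ad_{\exp(tY)}X)\chi_E$ is a right translate of $X\chi_E$, and
\begin{equation}\label{Ad}
\sum_{k\ge0}\frac{t^k}{k!}\,(\ad_Y^kX)\chi_E\ge0\qquad\text{for all }t\in\R .
\end{equation}
Put $Z_2:=[Y,Z_1]$. If $Z_2\in\mathfrak h$, then all terms with $k\ge2$ vanish, and \eqref{Ad} forces $Z_1\chi_E=0$. The subalgebra generated by $\mathfrak h$ and $Z_1$ then contradicts maximality. So $Z_2\notin\mathfrak h$.

The coefficients of the polynomial \eqref{Ad} are linear combinations of finitely many of its values. Hence $Z_2\chi_E$ is a Radon measure. Moreover $D_\lambda Z_2=\lambda^lZ_2$ with $l\ge2$. For $x\in\M$ and a compact set $T\subset\G$ we have
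\[
|Z_2\chi_{D_{1/r}(x^{-1}E)}|(T)=r^{l-n}\,|Z_2\chi_E|(xD_rT).
\]
By (H2), for $\Ha^a$-a.e.\ $x$ this tends to $0$ as $r\to0$, for every $T$. In case (b) we apply (H2) to the images under $w$ of the restrictions of $|Z_2\chi_E|$ to the slabs $\{|h|\le N\}$, $N=1,2,\dots$

Choose such a point $x\in S(E)$ at which (H3) also holds. Let $E'$ be a subsequential limit of $D_{1/r_j}(x^{-1}E)$ along the sequence given by (H3). Then $E'$ has constant normal $X$, and $\Ha^a(S(E'))>0$ by (2). Both $\mathfrak h$ and $Z_2$ annihilate $\chi_{E'}$. This contradicts maximality.
\end{proof}

\section{Existence of flat blow-ups}

\begin{theorem}\label{thmB}
Let $E$ be a $\Lambda$-minimizer in an open subset of a Carnot group. Then the set $\Sigma(E)$ of points of $\partial E$ at which no blow-up is a vertical half-space satisfies
\[
\dim\Sigma(E)\le Q-2 .
\]
\end{theorem}

We first replace $\Sigma(E)$ by closed sets. For $\eps>0$ define
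\begin{gather*}
\beta(E,x,r):=\min_{|v|=1}\big|(E_{x,r}\triangle S^+(v))\cap B(0,1)\big|,\\
\Sigma_\eps(E):=\{x\in\partial E:\beta(E,x,r)\ge\eps\text{ for all }0<r\le\eps\}.
\end{gather*}
If $\liminf_{r\to0}\beta(E,x,r)=0$, a diagonal argument gives a blow-up at $x$ that is a vertical half-space. So $\Sigma(E)\subset\bigcup_N\Sigma_{1/N}(E)$.

The function $\beta$ is continuous in $x$ and under $L^1_{loc}$ convergence of $E$. Hence $\Sigma_\eps(E)$ is relatively closed. Together with Remark \ref{bdry}, this also gives the following property of a set $E$ that is calibrated near $x$. If $r_j\to0$, then
\begin{equation}\label{closed}
E_{x,r_j}\to E',\quad \delta_{1/r_j}(x^{-1}\Sigma_\eps(E))\ni y_j\to y
\quad\Longrightarrow\quad y\in\Sigma_\eps(E').
\end{equation}

Let $\G_k=\exp(V_k\oplus\dots\oplus V_s)$, so that $\G_1=\G$ and $\G_{s+1}=\{0\}$. These subgroups are normal. A field is \emph{$\G_k$-invariant} if it has a representative that is constant on the cosets of $\G_k$.

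\begin{lem}\label{layer}
Let $a>Q-2$ and $1\le k\le s$. Let $(E,\sigma)$ be $0$-calibrated in $\G$. Suppose that $\sigma$ is $\G_{k+1}$-invariant and $\Ha^a(\Sigma_\eps(E))>0$. Then there is a pair $(E',\sigma')$, $0$-calibrated in $\G$, such that $\sigma'$ is $\G_k$-invariant and $\Ha^a(\Sigma_\eps(E'))>0$.
\end{lem}

\begin{proof}
\textbf{Step 1.} We average $\sigma$ along the $k$-th layer. For $\varrho>0$, let $\sigma^\varrho(x)$ be the average of $\sigma(x\exp v)$ over the ball $\{v\in V_k:|v|\le\varrho^k\}$.

The element $\exp v$ is central modulo $\G_{k+1}$, so $\sigma(x\exp v)=\sigma(\exp(v)x)$. Thus $\sigma^\varrho$ is also an average of left translates of $\sigma$, and therefore $\dive\sigma^\varrho=0$. Moreover $\sigma^\varrho$ is $\G_{k+1}$-invariant and $|\sigma^\varrho|\le1$. Since $\exp v\exp v'=\exp(v+v')$ modulo $\G_{k+1}$, we have
\begin{equation}\label{almostinv}
|\sigma^\varrho(x\exp v)-\sigma^\varrho(x)|\le C|v|\varrho^{-k}\qquad\text{for }v\in V_k .
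\end{equation}

Let $\lambda^\varrho$ be the defect of $\sigma^\varrho$ with respect to $E$. We apply \eqref{transl} to $\chi_E\nabla\eta$ and obtain
\begin{equation}\label{lin}
\lambda^\varrho(\eta)=\int_E\langle\sigma^\varrho-\sigma,\nabla\eta\rangle\,dx\le C(\eta)\,\varrho\qquad\text{for }\eta\in C_c^\infty(\G).
\end{equation}

\textbf{Step 2.} We choose the point of blow-up. Fix $\alpha>0$ with $Q-2+\alpha<a$. By \eqref{lin}, the points $x$ of a given bounded set that violate
\begin{equation}\label{goodpt}
\lambda^\varrho(B(x,\varrho))\le\varrho^{Q-1+\alpha}
\end{equation}
are covered by $C\varrho^{2-Q-\alpha}$ balls of radius $5\varrho$. By (H1), $\Ha^a$-a.e.\ point satisfies \eqref{goodpt} for all small dyadic $\varrho$. Choose such a point $x\in\Sigma_\eps(E)$ at which (H3) holds, and let $r_j$ be the corresponding sequence.

\textbf{Step 3.} We pass to the limit. Choose dyadic $\varrho_j\to0$ with
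\[
\varrho_j/r_j\to\infty,\qquad\varrho_j^{Q-1+\alpha}\,r_j^{1-Q}\to0 .
\]
Put $E_j=E_{x,r_j}$ and $\tau_j(y)=\sigma^{\varrho_j}(x\,\delta_{r_j}y)$. Then $\dive\tau_j=0$, and \eqref{goodpt} gives
\[
\lambda_{E_j,\tau_j}(B(0,\varrho_j/r_j))=r_j^{1-Q}\lambda^{\varrho_j}(B(x,\varrho_j))\to0 .
\]
By Lemma \ref{limit}, a subsequence converges to a $0$-calibrated pair $(E',\sigma')$. The fields $\tau_j$ are $\G_{k+1}$-invariant. By \eqref{almostinv}, $|\tau_j(y\exp v)-\tau_j(y)|\le C|v|(r_j/\varrho_j)^k\to0$ for $v\in V_k$. Hence $\sigma'$ is $\G_k$-invariant. Finally, $\Ha^a(\Sigma_\eps(E'))>0$ by (H3) and \eqref{closed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $\Ha^a(\Sigma_\eps(E))>0$ for some $\eps>0$ and $a>Q-2$. We apply (H3) to a compact subset of $\Sigma_\eps(E)$ of positive measure. By Proposition \ref{calib}, Lemma \ref{limit} and \eqref{closed}, we obtain a pair that satisfies the assumptions of Lemma \ref{layer} with $k=s$.

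We now apply Lemma \ref{layer} for $k=s,s-1,\dots,1$. The result is a set $E'$ with $\Ha^a(\Sigma_\eps(E'))>0$ that is calibrated by a constant vector $X$. Since $\mu_{E'}\ne0$, we have $|X|=1$, so $E'$ has constant normal $X$. This contradicts case (a) of Proposition \ref{reduction} with $S=\Sigma_\eps$.
\end{proof}

\section{Uniqueness of the blow-up}\label{secU}

In higher step, a point of the reduced boundary may have blow-ups that are not half-spaces. The main result of this section bounds the dimension of these points as well.

\begin{theorem}\label{thmC}
Let $E$ be a $\Lambda$-minimizer in an open subset of a Carnot group of step $s$. Outside a set of dimension at most
\[
Q-1-\frac1{2H_s+1},
\]
every $x\in\partial E$ belongs to $\partial^*E$ and satisfies $E_{x,r}\to S^+(\nu_E(x))$ in $L^1_{loc}$ as $r\to0$.
\end{theorem}

We will reduce the theorem to free groups, and until then we assume that $\G$ is free. A boundary with normal close to $X$ that is not flat contains two nearby points at different heights $h$. The dilations $A_\lambda$ preserve heights, so such a pair remains visible at all larger scales of $\W$. This is what allows us to count the pairs.

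Let $0<\delta\le\frac12$ and $R>0$. We call $p$ a \emph{$(\delta,R)$-point} of $E$ if $E$ has finite perimeter in $B(p,R)$, $p\in\partial E$, and
\[
X\chi_E(B(p,\varrho))\ge(1-\delta)\mu_E(B(p,\varrho))\qquad\text{for }0<\varrho<R .
\]
Case (2) of Lemma \ref{dens} applies at such points. No minimality is assumed in the next lemma.

\begin{lem}\label{cover}
Let $\eps>0$ and $a>q-2$. There are $\delta_0\in(0,\frac12]$, $R\ge4$ and a dyadic $L\ge2$ with the following property. Given a set $E$, let $J$ be the set of points $w(p)\in B_\W(0,1)$, where $p$ ranges over the $(\delta_0,R)$-points of $E$ for which there is a $(\delta_0,R)$-point $p'$ with
\[
|h(p)|,|h(p')|\le4,\qquad|h(p)-h(p')|\ge\eps,\qquad d_\W(w(p),w(p'))\le1/L .
\]
Then $J$ is covered by finitely many $d_\W$-balls with dyadic radii $\varrho_i\in[\frac1L,\frac12]$ and $\sum_i\varrho_i^a\le1$.
\end{lem}

\begin{proof}
For a set $F$ with constant normal $X$, let $S(F)$ be the set of $w\in\W$ such that $w\exp(tX)$ and $w\exp(t'X)$ lie in $\partial F$ for some $t,t'\in[-4,4]$ with $|t-t'|\ge\eps$. This set is closed, and it is empty for half-spaces. The map $S$ commutes with $A_\lambda$ and with left translations by $\W$. By Remark \ref{bdry}, case (b) of Proposition \ref{reduction} applies. Hence $\Ha^a(S(F))=0$.

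Suppose that the lemma fails for $\delta_0=1/j$, $R=j$ and $L=2^j$, with sets $E_j$ and $J_j$. Each $J_j$ is nonempty, so there is a bounded sequence of $(1/j,j)$-points $p_j$ of $E_j$. By Lemma \ref{dens}, for every fixed $\varrho$ and large $j$,
\[
\lambda_{E_j,X}(B(p_j,\varrho))\le\tfrac1j\mu_{E_j}(B(p_j,\varrho))\le C\varrho^{Q-1}/j .
\]
By Lemma \ref{limit} we may assume that $E_j\to F$, where $F$ has constant normal $X$.

The set $S(F)\cap\overline B_\W(0,1)$ is compact and $\Ha^a$-null. We cover it by finitely many open balls with dyadic radii $\varrho_i\le\frac12$ and $\sum\varrho_i^a\le1$. By Remark \ref{bdry}, every limit point of a sequence $w_j\in J_j$ belongs to $S(F)\cap\overline B_\W(0,1)$. So for large $j$ these balls cover $J_j$ and have radii at least $2^{-j}$. This is a contradiction.
\end{proof}

\begin{prop}\label{count}
Let $\eps\in(0,1)$ and $\gamma\in(0,2)$. There are $\delta,M,C>0$ with the following property. Let $K\ge1$ be dyadic. Let $(E,\sigma)$ be $\Lambda$-calibrated in $B(0,MK)$ with $\Lambda K\le\delta$, and let $\tau:B(0,MK)\to V_1$ be a continuous map with oscillation at most $\delta/(4K)$. Let $N$ be the set of $x\in\partial E\cap B(0,K)$ for which there are a unit vector $v\in V_1$ and a point $y\in\partial E\cap B(x,1)$ with
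\begin{equation}\label{nonflat}
\int_{B(x,1)}|\nu_E-v|^2\,d\mu_E\le\delta^2,\qquad|\langle(x^{-1}y)^1,v\rangle|\ge4\eps .
\end{equation}
Then the number of unit balls needed to cover $N$ is at most
\[
CK^{Q-1-\gamma}+CK^2\int_{B(0,MK)}|\nu_E-\tau|^2\,d\mu_E .
\]
\end{prop}

\begin{proof}
Let $\delta_0,R,L$ be given by Lemma \ref{cover} with $a=q-\gamma$. Put $M=100R$, and take $\delta\le\min\{\delta_0/2,c_0/M\}$. We will impose one more smallness condition on $\delta$ in Step 4. We write $\mu=\mu_E$ and $\nu=\nu_E$, and we denote by $I$ the integral in the statement.

Let $X$ be a unit vector closest to $\tau(0)$. Then $|\nu-X|\le2|\nu-\tau(0)|\le2|\nu-\tau|+\delta/(2K)$. Hence
\begin{equation}\label{tilt}
\lambda^2|\nu-X|^2\le8\lambda^2|\nu-\tau|^2+\delta^2/2\qquad\text{for }1\le\lambda\le K .
\end{equation}

\textbf{Step 1.} We introduce stretched balls. For $1\le\lambda\le K$ put $B^\lambda(p,\varrho)=p\,A_\lambda B(0,\varrho)$. These are the balls of the left invariant distance $d^\lambda(x,y)=d(A_\lambda^{-1}x,A_\lambda^{-1}y)$, which satisfies $d/\lambda\le d^\lambda\le d$.

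Let $p\in\partial E\cap B(0,K+2)$. We test $\lambda_{E,\sigma}=0$ with the function $\min\{1,(2-d^\lambda(p,\cdot)/\varrho)_+\}$ and obtain
\begin{equation}\label{up}
\mu(B^\lambda(p,\varrho))\le C\lambda^q\varrho^{Q-1}\qquad\text{for }\varrho\le5R .
\end{equation}

Consider the condition
\begin{equation}\label{G}
\lambda^2\int_{B^\lambda(p,\varrho)}|\nu-X|^2\,d\mu\le\delta^2\mu(B^\lambda(p,\varrho)).
\end{equation}
For a Borel set $T$ we have $D\chi_{A_\lambda^{-1}E}(T)=\lambda^{-q}\int_{A_\lambda T}A_\lambda\nu\,d\mu$. Moreover $|A_\lambda\nu-X|\le\lambda|\nu-X|$. If \eqref{G} holds and $T=B(A_\lambda^{-1}p,\varrho)$, the Cauchy--Schwarz inequality gives
\[
\mu_{A_\lambda^{-1}E}(T)\le(1+\delta)\lambda^{-q}\mu(B^\lambda(p,\varrho)),\qquad
X\chi_{A_\lambda^{-1}E}(T)\ge(1-\delta)\lambda^{-q}\mu(B^\lambda(p,\varrho)).
\]
Suppose that \eqref{G} holds for all $\varrho<\varrho_0$, where $\varrho_0\le R$. Then $A_\lambda^{-1}p$ is a $(\delta_0,\varrho_0)$-point of $A_\lambda^{-1}E$, and Lemma \ref{dens} gives
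\begin{equation}\label{low}
\mu(B^\lambda(p,\varrho_0))\ge c\lambda^q\varrho_0^{Q-1}.
\end{equation}

We call $p\in\partial E\cap B(0,K+2)$ \emph{good} if \eqref{G} holds for all $\varrho<R$ and all dyadic $\lambda\in[1,K]$. Otherwise we call it \emph{bad}.

\textbf{Step 2.} We show that the bad points have measure at most $CK^2I$. Fix $\lambda$. By \eqref{tilt} and Chebyshev's inequality, the points with $\lambda|\nu(p)-X|\ge\delta$ have measure at most $16\delta^{-2}\lambda^2I$. By Lemma \ref{dens} and the Lebesgue differentiation theorem, $\mu$-a.e.\ point belongs to $\partial^*E$.

Let $p\in\partial^*E$ satisfy $\lambda|\nu(p)-X|<\delta$. Since $B(p,\varrho)\subset B^\lambda(p,\varrho)\subset B(p,\lambda\varrho)$, Lemma \ref{dens} shows that \eqref{G} holds for all small $\varrho$. Suppose that it fails for some radius less than $R$, and let $\varrho_0>0$ be the infimum of such radii. Choose one of them, $\varrho$, in $[\varrho_0,2\varrho_0]$. By \eqref{tilt}, \eqref{low} and \eqref{up},
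\[
16\lambda^2\int_{B^\lambda(p,\varrho)}|\nu-\tau|^2\,d\mu\ge\delta^2\mu(B^\lambda(p,\varrho))\ge c\,\delta^2\mu(B^\lambda(p,5\varrho)).
\]
By the $5r$-covering lemma for $d^\lambda$, these points have measure at most $C\delta^{-2}\lambda^2I$. The claim follows by summing over dyadic $\lambda\in[1,K]$.

\textbf{Step 3.} Let $P$ be the set of good points $p$ for which there is a good point $p'$ with $d(p,p')\le3$ and $|h(p)-h(p')|\ge\eps$. We show that $P$ is covered by $CK^{Q-1-\gamma}$ unit balls.

Take a maximal family $\{p_i\}\subset P$ whose mutual $d^K$-distances are at least $1$. The balls $B^K(p_i,\frac12)$ are disjoint and contained in $B(0,4K)$. Each has measure at least $cK^q$ by \eqref{low}, while $\mu(B(0,4K))\le CK^{Q-1}$. So there are at most $CK^{Q-1-q}$ points $p_i$. It is therefore enough to cover each set $P_i=P\cap B^K(p_i,1)$ by $CK^a$ unit balls.

After a left translation we may assume that $p_i=0$. If $p\in P_i$ and $p'$ is its partner, then
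\[
|h(p)|\le1,\qquad|h(p')|\le4,\qquad w(p)\in B_\W(0,C_0K),\qquad d_\W(w(p),w(p'))\le C_0 ,
\]
where $C_0\ge1$ depends only on $\G$. For the last bound, note that $w(p)^{-1}w(p')=\exp(h(p)X)\,p^{-1}p'\exp(-h(p')X)$ lies in a fixed compact set.

Let $w_0\in\W$, and let $\lambda$ be dyadic with $C_0L\le\lambda\le K$. The map $x\mapsto A_\lambda^{-1}(w_0^{-1}x)$ preserves $h$ and divides the $d_\W$-distances between $\W$-components by $\lambda$. By Step 1, it sends good points to $(\delta_0,R)$-points of $A_\lambda^{-1}(w_0^{-1}E)$. Lemma \ref{cover} then shows that $w(P_i)\cap B_\W(w_0,\lambda)$ is covered by balls with dyadic radii $\lambda_l\in[\lambda/L,\lambda/2]$ and $\sum_l\lambda_l^a\le\lambda^a$.

We start from a cover of $w(P_i)$ by a bounded number of balls of radius $K$, and we repeat this subdivision until all radii are less than $C_0L$. The sum of the $a$-th powers of the radii never increases, and the final radii are at least $1$. So the final cover has at most $CK^a$ balls. For each of these balls $B$, the set $\{x:w(x)\in B,\ |h(x)|\le1\}$ has bounded $d$-diameter. This proves the claim.

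\textbf{Step 4.} Let $x\in N$, with $y$ and $v$ as in \eqref{nonflat}. Suppose first that $B(x,\eps)$ or $B(y,\eps)$ contains no good point. By Lemma \ref{dens}, the bad points in $B(x,2)$ then have measure at least $c\eps^{Q-1}$. By Step 2, such points $x$ are covered by $CK^2I$ unit balls.

Otherwise there are good points $p\in B(x,\eps)$ and $p'\in B(y,\eps)$. We have $B(x,1)\subset B(p,2)$. So \eqref{nonflat}, condition \eqref{G} with $\lambda=1$ and $\varrho=2$, and Lemma \ref{dens} give $|v-X|\le C_1\delta$, where $C_1$ depends only on $\G$. We require $C_1\delta\le\eps$. Then $|h(x)-h(y)|\ge3\eps$, and hence $|h(p)-h(p')|\ge\eps$. Thus $p\in P$, and $x$ lies within distance $1$ of $P$. Step 3 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
\textbf{Step 1.} Assume that $\G$ is free. Let $U'$ be as in Proposition \ref{approx}, and let $S\subset\partial E\cap U'$ be compact. Fix $\eps\in(0,1)$ and $\gamma\in(0,2)$, and let $\delta$ and $M$ be given by Proposition \ref{count}. For small dyadic $r$, let $N_r$ be the set of $x\in S$ for which there are a unit vector $v$ and a point $y\in\partial E\cap B(x,r)$ with
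\[
r^{1-Q}\int_{B(x,r)}|\nu_E-v|^2\,d\mu_E\le\delta^2,\qquad|\langle(x^{-1}y)^1,v\rangle|\ge4\eps r .
\]
Let $K$ be the largest dyadic number with $K^{4H_s+2}\le c_1/r$, where $c_1>0$ is a small constant, and put $t=K^{-4}$. Note that $Kr\to0$ as $r\to0$.

Take a maximal $Kr$-separated family $\{x_i\}\subset S$. By Lemma \ref{dens}, it has at most $C(Kr)^{1-Q}$ elements. The balls $B(x_i,MKr)$ have bounded overlap. On each of them, the oscillation of $\sigma_t$ is at most
\[
CMKr\,t^{-H_s}\le CMc_1/K\le\delta/(4K),
\]
provided that $c_1$ is small enough.

We apply Proposition \ref{count} to $E_{x_i,r}$ with $\tau(y)=\sigma_t(x_i\delta_ry)$, and we sum over $i$. By Proposition \ref{approx}, the number of balls of radius $r$ needed to cover $N_r$ is at most
\[
Cr^{1-Q}(K^{-\gamma}+K^2t)\le Cr^{1-Q+\gamma/(4H_s+2)} .
\]
We apply (H1) for $\eps=\frac12,\frac13,\dots$, and we add the exceptional set of Theorem \ref{thmA}. Outside a set of dimension at most $Q-1-\gamma/(4H_s+2)$, every $x\in S$ belongs to $\partial^*E$ and, for each of these $\eps$, to only finitely many $N_r$.

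For such a point $x$, the vector $v=\nu_E(x)$ satisfies the first condition in the definition of $N_r$ for all small $r$. Therefore
\[
\sup\{|\langle(x^{-1}y)^1,v\rangle|:y\in\partial E\cap B(x,r)\}=o(r).
\]
Let $E'$ be a blow-up at $x$. By lower semicontinuity, $\partial E'\subset\{y:\langle y^1,v\rangle=0\}$. By Lemma \ref{dens}, both $E'$ and its complement have positive measure. Since $x\in\partial^*E$, the set $E'$ has constant normal $v$. Hence $E'=S^+(v)$. Letting $\gamma\to2$ proves the theorem for free groups.

\textbf{Step 2.} For a general $\G$, let $\F$ be the free Carnot group with the same first layer and the same step, and let $\widetilde Q$ be its homogeneous dimension. Let $\pi:\F\to\G$ be the homomorphism that is the identity on $V_1$. It is surjective and $1$-Lipschitz, and it commutes with the dilations.

For $\eta\in C_c^\infty(\F)$, let $\bar\eta$ be its integral along the fibres of $\pi$. With a suitable normalization of the Haar measure of $\ker\pi$, we have
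\[
X_i\bar\eta=\overline{X_i\eta},\qquad\int_\F\eta\,(f\circ\pi)=\int_\G\bar\eta f .
\]
It follows that $\widetilde E=\pi^{-1}(E)$ has locally finite perimeter, with $\int\eta\,d\mu_{\widetilde E}=\int\bar\eta\,d\mu_E$. It also follows that $(\widetilde E,\sigma\circ\pi)$ is $\Lambda$-calibrated in $\pi^{-1}(U)$ whenever $(E,\sigma)$ is $\Lambda$-calibrated in $U$. Since $\widetilde E_{x,r}=\pi^{-1}(E_{\pi(x),r})$, we have $\Sing(\widetilde E)=\pi^{-1}(\Sing(E))$.

Eilenberg's inequality \cite[2.10.25]{F1} states that, for $T\subset\F$ and $a\ge0$,
\[
\int^*_\G\Ha^{\widetilde Q-Q}(T\cap\pi^{-1}(y))\,d\Ha^a(y)\le C\,\Ha^{a+\widetilde Q-Q}(T).
\]
Every fibre of $\pi$ has positive $\Ha^{\widetilde Q-Q}$-measure. Taking $T=\Sing(\widetilde E)$ and using Step 1, we get $\Ha^a(\Sing(E))=0$ for all $a>Q-1-1/(2H_s+1)$. At a point $x\in\partial^*E\setminus\Sing(E)$, the limiting half-space has normal $\nu_E(x)$. Together with Theorem \ref{thmA}, this completes the proof.
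\end{proof}

\section{Examples}

The following cone belongs to the family of minimizers studied in \cite{CHY,R}. We include it to show that, in every step, none of our three bounds can be lowered below $Q-3$.

\begin{exa}
In $\HH^1$ we use coordinates in which $X_1=\partial_x$ and $X_2=\partial_y+x\partial_z$. Put
\[
f=z+\tfrac12x|x|,\qquad E=\{f>0\},\qquad\sigma=\tfrac1{\sqrt2}\big(X_1+\operatorname{sgn}(x)X_2\big).
\]
Then $\dive\sigma=0$ and $\nabla f=|x|X_1+xX_2=|\nabla f|\,\sigma$. Approximating $\chi_E$ by nondecreasing smooth functions of $f$, we see that $(E,\sigma)$ is $0$-calibrated.

Suppose that $E\triangle F$ is bounded, and let $\eta\ge0$ be a test function equal to $1$ near its closure. Then $0\le\lambda_{F,\sigma}(\eta)=\int\eta\,d\mu_F-\int\eta\,d\mu_E$. So $E$ is a $0$-minimizer.

The set $E$ is invariant under dilations and under left translations along the $y$-axis. Hence, at each point of this axis, the only blow-up is $E$ itself, whose normal is not constant. The axis is therefore contained in $\Sigma(E)$, in $\Sing(E)$ and in $\partial E\setminus\partial^*E$. Its dimension is $1=Q-3$.

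Now let $\pi:\G\to\HH^1$ be a surjective graded homomorphism whose restriction to $V_1$ is an orthogonal projection. Such a map exists for free groups and for model filiform groups of every step $s\ge2$. As in the last proof, $\pi^{-1}(E)$ is a $0$-minimizer. Its three singular sets contain the preimage of the $y$-axis, which is a homogeneous subgroup of dimension $Q-3$.
\end{exa}

\begin{rem}
It follows that the supremum of $\dim\Sigma(E)-Q$, over all Carnot groups and all minimizers, lies between $-3$ and $-2$. We do not know its value. We also do not know whether the dependence on the step can be removed from Theorems \ref{thmA} and \ref{thmC}.
\end{rem}

\end{document}
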